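# Hedgehogs, Circle Maps and Paths of Commuting Diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Pérez-Marco associated an analytic circle diffeomorphism to each Siegel compact, and so to each hedgehog, of an irrationally indifferent germ. We show that this construction is a bijection. Every analytic circle diffeomorphism with irrational rotation number bounds a Siegel compact, and every analytic conjugacy of circle maps extends conformally across the compacta. The existence proof applies to any finite family of commuting smooth circle diffeomorphisms, and shrinking the resulting compact deforms the family to rotations. It follows that the spaces of $C^\infty$ actions of $\mathbf Z^d$ on the circle and on the interval are path connected. This settles the global form of a problem of Rosenberg.*

*AMS Subject Classification: 37F50, 37E10, 37C85*

## 1. Introduction.

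Let $f(z)=e^{2\pi i\alpha}z+O(z^2)$ be a holomorphic germ with $\alpha$ irrational. It is conjugate to a rotation when $\alpha$ is a Brjuno number, and otherwise it need not be ([Yo1]). In either case Pérez-Marco ([PM1]) found invariant continua $K$ containing the fixed point. These are the *Siegel compacta*, called *hedgehogs* when $f$ is nonlinearizable. By uniformizing the complement of $K$ he turned $f$ into an analytic circle diffeomorphism with rotation number $\alpha$. Much of what is known about hedgehogs comes from this circle map, including the recent proof of their unique ergodicity ([PM3]).

Biswas ([Bi1]) proved that a nonlinearizable germ is determined by its rotation number and a hedgehog, taken up to maps conformal on a full neighbourhood of the hedgehog. He asked for a structure classifying hedgehogs, comparable to the Martinet–Ramis invariants of parabolic germs. He also left open the precise sense in which a hedgehog is a degenerate linearization domain.

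We show that the circle map is a complete invariant of the pair $(f,K)$, and that every analytic circle diffeomorphism with irrational rotation number occurs (Theorem 3.1). No arithmetic condition is needed. The circle map records only the dynamics outside $K$, and hedgehogs can have positive area ([Bi2]), so completeness is not a matter of removability. It implies that hedgehogs carry no invariant line fields. It also implies that when linearizable circle maps converge to a map with irrational rotation number, the linearization domains they bound converge to the compact bounded by the limit. The situation resembles that of a degenerate Kleinian group on a Bers boundary, which is determined by its conformal boundary and its ending lamination.

The construction also applies to a problem in real dynamics. In the 1970s Rosenberg asked whether the space of commuting pairs of smooth circle diffeomorphisms is locally path connected (see [Yo1], [EN1]). To our knowledge even its connectedness has remained open, as has path connectedness for the interval, which arises in deforming foliations of 3-manifolds ([Ey]). Path connectedness was proved in class $C^1$ by Navas ([Na]) and in class $C^{1+ac}$ by Eynard-Bontemps and Navas ([EN2]). In class $C^\infty$, Bonatti and Eynard-Bontemps ([BE]) proved connectedness for the interval and for non-free $\mathbf Z^2$-actions on the circle. Fayad and Khanin ([FK]) linearized the actions with simultaneously Diophantine rotation numbers.

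We prove path connectedness in classes $C^\infty$ and $C^\omega$, for the circle and the interval (Theorem 3.2). A commuting family bounds a common compact, which is filtered by invariant subcompacta shrinking to a point. The circle maps of these subcompacta form the path. We also obtain local path connectedness at the linearizable actions. At the other actions we do not settle Rosenberg's local question.

Several ingredients come from earlier work. Gluing a rotating disk to a circle map is Ghys's surgery (see [Do]), and taking limits of invariant disks is the method of [PM1]. The averaging in Lemma 3.5 goes back to Herman ([He]) and Navas ([Na]). The curves of Lemma 3.7 are a version of Pérez-Marco's quasi-invariant curves ([PM2]), based on an estimate of Yoccoz ([Yo2]). The matching of orbits along such curves is also used in [PM3].

## 2. Preliminaries.

Let $\mathbf D$ be the unit disk, $\mathbf T$ the unit circle and $\mathbf E=\{|z|>1\}$. Diffeomorphisms preserve orientation. A *full continuum* is a compact connected subset of $\mathbf C$ with more than one point and with connected complement.

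**Definition 2.1 (Siegel pair).** A *Siegel pair* $(f,K)$ consists of a full continuum $K\ni0$ and a map $f$ univalent near $K$, with $f(K)=K$, $f(0)=0$ and $f'(0)=e^{2\pi i\alpha}$, $\alpha\in\mathbf R-\mathbf Q$. We call $K$ a *Siegel compact* of $f$. An *isomorphism* of Siegel pairs is a univalent map defined near $K_1$ which fixes $0$, takes $K_1$ onto $K_2$ and conjugates $f_1$ to $f_2$.

**Definition 2.2 (Circle map).** Let $f$ be univalent near a full continuum $K$, with $f(K)=K$. Let $\psi:\mathbf E\to\mathbf C-K$ be the conformal map with $\psi(z)=az+O(1)$, where $a>0$ is the capacity of $K$. By reflection, $\psi^{-1}\circ f\circ\psi$ extends to an analytic diffeomorphism of $\mathbf T$, the *circle map* of $(f,K)$.

In the same way, an isomorphism induces an analytic conjugacy of circle maps.

**Theorem 2.3 ([PM1]).** *An irrationally indifferent germ has arbitrarily small Siegel compacta. The circle map of a Siegel pair has rotation number $\alpha$.*

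**Theorem 2.4 ([Bi1], Theorem 3.1).** *Let $K$ be a hedgehog of a nonlinearizable germ. If $T(z)=z+O(z^2)$ is univalent near $K$ and $T(K)=K$, then $T$ is the identity.*

**Theorem 2.5 (Denjoy, see [He]).** *A $C^2$ circle diffeomorphism $g$ with irrational rotation number $\alpha$ is topologically conjugate to the rotation by $\alpha$. For each convergent $p/q$ of $\alpha$ we have $|\log(g^q)'|\le\operatorname{Var}(\log g')$.*

We use the classical distortion theorems for univalent functions ([Po]) and the following facts.

**Theorem 2.6 (see [AIM]).**

*(a) If $H$ is a quasisymmetric homeomorphism of $\mathbf T$, there are conformal maps $\eta$ of $\mathbf D$ and $\psi$ of $\mathbf E$ onto the two sides of a quasicircle, with $\psi=\eta\circ H$ on $\mathbf T$. They are unique if $\eta(0)=0$ and $\psi(z)=z+O(1)$. Quasicircles have zero area and are removable for quasiconformal homeomorphisms.*

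*(b) The $Q$-quasiconformal homeomorphisms of $\mathbf C$ fixing $0$ and $1$ form a compact family. On any open set, a bound $|\mu|\le\kappa$ on Beltrami coefficients passes to limits.*

*(c) A $Q$-quasiconformal homeomorphism $F$ whose Beltrami coefficient $\mu$ is $C^\infty$ on an open set is a $C^\infty$ diffeomorphism there. On compact subsets its $C^m$ norm is bounded in terms of $Q$, $\sup|F|$ and the $C^{m+1}$ norm of $\mu$.*

A quasiconformal homeomorphism of $\mathbf E$ will always be extended by reflection to $\mathbf C$. By (b), those of dilatation at most $Q$ form a compact family.

## 3. Results.

Our two main results are the following.

**Theorem 3.1.** *Let $g$ be an analytic circle diffeomorphism with irrational rotation number. There is a unique univalent map $\psi:\mathbf E\to\mathbf C-\{0\}$, $\psi(z)=z+O(1)$, such that $\psi\circ g\circ\psi^{-1}$ extends holomorphically over $K=\mathbf C-\psi(\mathbf E)$ to a map $f$ fixing $0$. The pair $(f,K)$ is a Siegel pair.*

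*Every analytic conjugacy between the circle maps of two Siegel pairs is induced by a unique isomorphism. Thus isomorphism classes of Siegel pairs correspond bijectively to analytic conjugacy classes of analytic circle diffeomorphisms with irrational rotation number.*

**Theorem 3.2.** *Let $g_1,\dots,g_d$ be commuting $C^\infty$ diffeomorphisms of $\mathbf T$.*

*(a) They are joined to rotations by a path $(g_{1,t},\dots,g_{d,t})_{0\le t\le\infty}$ of commuting $C^\infty$ diffeomorphisms. The path is continuous in the $C^\infty$ topology, and the rotation numbers are constant along it. If the $g_i$ are analytic, the $g_{i,t}$ are holomorphic on a fixed complex neighbourhood and depend continuously on $t$ there.*

*(b) The same holds for commuting diffeomorphisms of a compact interval, the path ending at the identity.*

*(c) Let $\rho$ be a $C^\infty$ action of $\mathbf Z^d$ on $\mathbf T$ which is smoothly conjugate to an action by rotations. For every neighbourhood $\mathcal U$ of $\rho$, all actions close enough to $\rho$ can be joined to $\rho$ within $\mathcal U$.*

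*In particular the spaces of $C^\infty$ actions, and of analytic actions, of $\mathbf Z^d$ on the circle and on the interval are path connected.*

We first construct the compacta, which gives Theorem 3.2 and the existence part of Theorem 3.1. Uniqueness is proved afterwards.

A *flat extension* of a circle diffeomorphism $g$ is a quasiconformal homeomorphism $G$ of $\overline{\mathbf E}$, equal to $g$ on $\mathbf T$, whose Beltrami coefficient is $C^\infty$ and vanishes to infinite order on $\mathbf T$.

**Lemma 3.3.** *Every $C^\infty$ circle diffeomorphism $g$ has a flat extension. It can be taken holomorphic near $\mathbf T$ if $g$ is analytic, and commuting with $z\mapsto\bar z$ if $g$ does. If $g$ tends to a rotation in $C^\infty$, flat extensions can be chosen whose Beltrami coefficients tend to $0$ uniformly, and in $C^\infty$ on bounded sets.*

**Proof:** Lift $g$ by $z\mapsto e^{2\pi iz}$ and write $g(x)=x+\sum c_ke^{2\pi ikx}$. Let $\chi:\mathbf R\to[0,1]$ be smooth, even, equal to $1$ near $0$ and supported in $[-1,1]$. For $z=x+iy$ put
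$$A(z)=z+\sum_k c_k\,\chi(ky)e^{2\pi ikz},\qquad B(z)=g(x)+i\int_0^y\big(\chi(s)g'(x)+1-\chi(s)\big)\,ds .$$
The series converges in $C^\infty$ and each term is holomorphic near $\mathbf R$. So $\bar\partial A$ vanishes to infinite order on $\mathbf R$. For the analytic assertion we take instead for $A$ the holomorphic extension of $g$.

The map $B$ is a bi-Lipschitz diffeomorphism of $\mathbf C$ with the same 1-jet as $A$ along $\mathbf R$. Hence $G=B+\chi(y/\delta)(A-B)$ is $O(\delta)$-close to $B$ in $C^1$, and is a bi-Lipschitz diffeomorphism for small $\delta$. It commutes with $z\mapsto z+1$ and descends to a flat extension. The formulas respect the symmetry. Near a rotation we may take $\delta=1$, which gives the last assertion. $\diamond$

**Proposition 3.4.** *Let $g_1,\dots,g_d$ be commuting $C^\infty$ circle diffeomorphisms with rotation numbers $\alpha_i$ and flat extensions $G_i$. There are a decreasing family of full continua $K_t\ni0$, $t\ge0$, conformal maps $\psi_t:\mathbf E\to\mathbf C-K_t$ with $\psi_t(z)=e^{-t}z+O(1)$, and quasiconformal homeomorphisms $f_i$ of $\mathbf C$ fixing $0$, such that:*

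*(a) $f_i\circ\psi_0=\psi_0\circ G_i$, and $\bar\partial f_i=0$ almost everywhere on $K_0$.*

*(b) $f_i(K_t)=K_t$ for all $t$.*

*(c) The boundary values $g_{i,t}$ of the maps $G_{i,t}=\psi_t^{-1}\circ f_i\circ\psi_t$ commute, and have rotation numbers $\alpha_i$.*

*(d) $G_{i,t}$ is continuous in $t$, and tends to $z\mapsto e^{2\pi i\alpha_i}z$ as $t\to\infty$, locally uniformly on $\mathbf C$.*

*If the $G_i$ commute with $z\mapsto\bar z$, the $G_{i,t}$ can be taken to do so as well.*

The rotation numbers are arbitrary here. We need a weak form of linearization which always holds.

**Lemma 3.5.** *For every $\epsilon>0$ there is a quasisymmetric homeomorphism $H$ of $\mathbf T$ such that the maps $k_i=H\circ g_i\circ H^{-1}$ are $C^1$ diffeomorphisms with $|\log k_i'|\le2\epsilon$. If the $g_i$ commute with $z\mapsto\bar z$, so does $H$.*

**Proof:** We work on $\mathbf R/\mathbf Z$. Let $P$ be the set of points which are periodic for some $g_i$ with Lyapunov exponent of modulus at least $\epsilon$. All periodic points of $g_i$ have the same period, so $P$ is closed and discrete, hence finite. By commutativity it is invariant under every $g_i$.

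Choose $0<\tau\le1$ with $\tau|\log g_i'|\le\epsilon$ for all $i$. Let $H_0$ be a homeomorphism which is a smooth diffeomorphism off $P$ and equals $a+y\mapsto a+\operatorname{sign}(y)|y|^\tau$ near each $a\in P$. It is quasisymmetric. Write $g_i(a+y)=g_i(a)+y\,r(y)$. The derivative of $H_0\circ g_i\circ H_0^{-1}$ at $H_0(a+y)$ is $r(y)^{\tau-1}g_i'(a+y)$, which tends to $g_i'(a)^\tau$ as $y\to0$. After conjugating by $H_0$ we may therefore assume that the $g_i$ are $C^1$ diffeomorphisms whose periodic orbits all have exponent of modulus at most $\epsilon$.

If $\alpha_i$ is rational, the ergodic measures of $g_i$ are carried by periodic orbits. If $\alpha_i$ is irrational, then $\frac1N\log(g_i^N)'$ converges uniformly to a constant by unique ergodicity, and the constant is $0$ because $\int(g_i^N)'=1$. In both cases $\frac1N|\log(g_i^N)'|\le2\epsilon$ for large $N$.

Write $g^l=g_1^{l_1}\circ\dots\circ g_d^{l_d}$, and let $u$ be the average of $\log(g^l)'$ over $l\in\{0,\dots,N-1\}^d$. Telescoping gives
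$$u\circ g_i+\log g_i'-u=N^{-d}\sum_{l:\ l_i=0}\log(g_i^N)'\circ g^l ,$$
which has modulus at most $2\epsilon$. We conjugate by the $C^1$ diffeomorphism fixing $0$ whose derivative is proportional to $e^u$. Both conjugacies can be taken odd when the $g_i$ are odd. $\diamond$

**Proof of Proposition 3.4:** Take $H_n$ and $k_{i,n}$ from Lemma 3.5, with $|\log k_{i,n}'|\le1/n$. Let $\eta_n,\psi^{(n)}$ be the normalized maps of Theorem 2.6(a) for $H_n$. Define a homeomorphism $f_{i,n}$ of $\mathbf C$ by
$$f_{i,n}(\psi^{(n)}(z))=\psi^{(n)}(G_i(z)),\qquad f_{i,n}(\eta_n(r\zeta))=\eta_n(r\,k_{i,n}(\zeta)),$$
for $|z|\ge1$, $0\le r\le1$ and $\zeta\in\mathbf T$. The two definitions agree on the quasicircle. So $f_{i,n}$ is $Q$-quasiconformal with $Q$ independent of $n$, and its Beltrami coefficient has modulus at most $1/n$ on $\eta_n(\mathbf D)$.

The closed disks $\eta_n(r\overline{\mathbf D})$ are invariant under all the $f_{i,n}$, and their capacity increases continuously from $0$ to $1$. Let $\psi^{(n)}_t(z)=e^{-t}z+O(1)$ uniformize the exterior of the one with capacity $e^{-t}$. Put
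$$G^{(n)}_{i,t}=(\psi^{(n)}_t)^{-1}\circ f_{i,n}\circ\psi^{(n)}_t .$$
On $\mathbf T$ these $d$ maps are simultaneously topologically conjugate to the $g_i$. They therefore commute on $\mathbf T$ and have rotation numbers $\alpha_i$.

Suppose $w:\mathbf E\to\mathbf E$ is univalent and $w(z)=e^az+O(1)$ with $a\ge0$. By the Schwarz lemma $\log(w(z)/z)$ has nonnegative real part. Hence
$$\Big|\log\frac{w(z)}z\Big|\le a\,\frac{|z|+1}{|z|-1},\qquad \log\Big|\frac{w(z)}z\Big|\ge a\,\frac{|z|-1}{|z|+1}.\tag{1}$$
The maps $e^t\psi^{(n)}_t$ omit $0$, so they lie in a compact family. For $s\le t$ we have $\psi^{(n)}_s=\psi^{(n)}_t\circ w$ with $a=t-s$, so (1) gives equicontinuity in $t$. Along a subsequence, $\psi^{(n)}_t(z)\to\psi_t(z)$ locally uniformly in $(t,z)$. The sets $K_t=\mathbf C-\psi_t(\mathbf E)$ are decreasing full continua containing $0$.

The map $f_{i,n}$ fixes $0$ and sends $\psi^{(n)}_0(2)$ to $\psi^{(n)}_0(G_i(2))$. Both points have nonzero limits. Passing to a further subsequence, $f_{i,n}$ converges to a quasiconformal homeomorphism $f_i$ with $f_i\circ\psi_0=\psi_0\circ G_i$.

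Fix $t$. Any limit $G$ of the $Q$-quasiconformal maps $G^{(n)}_{i,t}$ preserves $\mathbf E$ and satisfies $\psi_t\circ G=f_i\circ\psi_t$. This proves (b). It also shows that $G^{(n)}_{i,t}\to G_{i,t}$ uniformly on $\mathbf T$, which proves (c). The same compactness argument shows that $G_{i,t}$ is continuous in $t$.

Let $\mu_i$ be the Beltrami coefficient of $G_i$. For $\delta>0$ and large $n$, the interior of the curve $\psi^{(n)}_0(\{|z|=1+\delta\})$ contains a fixed neighbourhood of $K_0$. There the Beltrami coefficient of $f_{i,n}$ is bounded by $\max(1/n,\ \sup_{|z|\le1+\delta}|\mu_i|)$. Letting $n\to\infty$ and then $\delta\to0$ completes the proof of (a).

Put $w_t=\psi_t^{-1}\circ\psi_0$, so that $w_t(z)=e^tz+O(1)$, and let $\theta_t=w_t^{-1}$. By (a), the Beltrami coefficient of $G_{i,t}$ on $\mathbf E$ is
$$\mu_{i,t}=(\mu_i\circ\theta_t)\,\overline{\theta_t'}/\theta_t'\ \text{ on }w_t(\mathbf E),\qquad \mu_{i,t}=0\ \text{ elsewhere.}\tag{2}$$
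If $w_t(z)$ stays bounded as $t\to\infty$, then $|z|\to1$ by (1). So $\mu_{i,t}\to0$ uniformly on bounded sets. Every limit of $G_{i,t}$ is thus a rotation, and its angle is $\alpha_i$ by (c). This proves (d).

Finally, the symmetry $z\mapsto\bar z$ is preserved at each step, by the uniqueness of the normalized conformal maps. $\diamond$

So far the $g_{i,t}$ are only known to be homeomorphisms. Formula (2) shows that they are smooth, however irregular the $K_t$ may be.

**Proof of Theorem 3.2:** (a) Apply Proposition 3.4 and drop the index $i$. We claim that $\mu_t$, extended by zero, is $C^\infty$ on $\{|\zeta|<2\}$ with bounds independent of $t$.

Let $\zeta=w_t(z)$ with $|\zeta|<2$. Then $|z|<2$ by (1). The distortion theorem for univalent maps of $\mathbf E$ gives
$$|w_t'(z)|\ge e^t(1-|z|^{-2})\ge\tfrac34(|z|-1).$$
By the one-quarter theorem, $\theta_t$ is univalent and bounded by $3$ on the disk of centre $\zeta$ and radius $r=(|z|-1)^2/6$. By the estimates of Cauchy and Koebe, the derivatives of order $j\ge1$ of $\theta_t$ and of $\log\theta_t'$ at $\zeta$ are at most $C_jr^{-j}$. So (2) and the flatness of $\mu$ give
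$$|D^m\mu_t(\zeta)|\le C_m(|z|-1)^{-2m}\max_{j\le m}|D^j\mu(z)|\le C_m'\,(|z|-1).\tag{3}$$
Here $C_m'$ depends only on $m$ and on the $C^{3m+1}$ norm of $\mu$ on $\{1\le|z|\le2\}$.

As $\zeta$ tends to the boundary of $w_t(\mathbf E)$ we have $|z|\to1$, so all derivatives of $\mu_t$ tend to $0$. A smooth function on an open set with this property extends smoothly by zero, as one sees by integrating along segments up to the boundary. This proves the claim.

After reflection, $G_t$ has a $C^\infty$ Beltrami coefficient on $\{1/2<|\zeta|<2\}$, with bounds independent of $t$. By Theorem 2.6(c) the $g_t$ are $C^\infty$ diffeomorphisms, uniformly bounded in each $C^m$. The path $t\mapsto g_t$ is continuous on $[0,\infty]$ in $C^0$, hence also in $C^\infty$. It starts at $g$, and the other properties are given by Proposition 3.4.

If $g$ is analytic, then $\mu=0$ on some annulus $\{1<|z|<R\}$. Since $|w_t(z)|\ge|z|$, the same is true of $\mu_t$. So all the $G_t$ are holomorphic on $\{1/R<|z|<R\}$.

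(b) A diffeomorphism $k$ of $[-1,1]$ lifts to a circle homeomorphism $g$ which fixes $\pm1$, commutes with $z\mapsto\bar z$, and satisfies $\operatorname{Re}g(z)=k(\operatorname{Re}z)$. Near an endpoint, in suitable analytic coordinates, this relation reads $g(s)^2=k(s^2)$. Thus $g(s)=s\sqrt{k(s^2)/s^2}$, and $g$ is a smooth diffeomorphism, analytic if $k$ is.

Conversely, let $g$ be a smooth symmetric diffeomorphism fixing $\pm1$. An even smooth function $F(s)$ is a smooth function of $s^2$, with derivative $\frac12\int_0^1F''(\tau s)\,d\tau$. So $g$ descends to a smooth diffeomorphism $k$, which depends continuously on $g$ in $C^\infty$. In the analytic case the formula $k(\frac12(z+1/z))=\frac12(g(z)+1/g(z))$ carries a fixed annulus of holomorphy to a fixed ellipse.

Now lift the given diffeomorphisms and apply the symmetric form of Proposition 3.4. The $g_{i,t}$ permute $\pm1$ and have rotation number $0$, so they fix $\pm1$. They descend to the required path.

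(c) We may assume that $\rho$ acts by rotations. Let $\rho_n\to\rho$, and use the extensions in the last assertion of Lemma 3.3. Take any sequence of times $t_n$. By (3), the actions at time $t_n$ on the path of $\rho_n$ are bounded in $C^\infty$. By (2) their dilatations tend to $1$, so every limit acts by rotations. The rotation numbers show that the limit is $\rho$. Hence the whole path of $\rho_n$ lies in $\mathcal U$ for large $n$. Its endpoint is joined to $\rho$ by a short path of rotations. $\diamond$

We turn to uniqueness.

**Proposition 3.6.** *For $\nu=1,2$, let $f_\nu,K_\nu,\psi_\nu$ be as in Definition 2.2. Suppose that an analytic diffeomorphism $k$ of $\mathbf T$ conjugates the first circle map to the second, and that their rotation number $\alpha$ is irrational. Then $\phi=\psi_2\circ k\circ\psi_1^{-1}$ extends to a univalent map near $K_1$, which takes $K_1$ onto $K_2$ and conjugates $f_1$ to $f_2$. Moreover $f_\nu$ has at most one fixed point in $K_\nu$.*

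The idea is that a function holomorphic near $K_\nu$ has almost no negative frequencies along the orbits. This forces the moments of $\phi$ to vanish.

Let $g$ be a lift to $\mathbf R$ of the first circle map, extended holomorphically to a strip. The lower half-plane covers $\mathbf E$, and we give it the hyperbolic metric. Let $p/q$ be a convergent of $\alpha$ with $q$ large. We write $a\preceq b$ if $a\le Cb$ with $C$ independent of $q$ and of the indices $m,j$ below, and $a\sim b$ if also $b\preceq a$.

**Lemma 3.7.** *There are points $z_m$, $m\in\mathbf Z$, in the lower half-plane, with increasing real parts and $z_{m+q}=z_m+1$, which have the following properties. Let $\sigma_m:[0,1]\to[z_m,z_{m+1}]$ be the affine path.*

*(a) $\max_m|\operatorname{Im}z_m|\to0$ as $q\to\infty$. The hyperbolic distances between distinct $z_m$ have a positive lower bound independent of $q$.*

*(b) For $0\le j\le q$ the path $g^j\circ\sigma_m$ is defined and has hyperbolic speed $\preceq1$. It lies in the hyperbolic disk $B_{m+jp}$, where $B_m$ has centre $z_m$ and a radius $R$ independent of $q$.*

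**Proof:** By Theorem 2.5 there is an increasing homeomorphism $h$ with $h(s+1)=h(s)+1$ and $g(h(s))=h(s+\alpha)$. Put $x_m=h(m/q)$, $I_m=[x_m,x_{m+1}]$ and $\ell_m=|I_m|$. Then $\max\ell_m\to0$.

Let $p'/q'$ be the preceding convergent and $\delta=|q'\alpha-p'|$, so that $1/(2q)<\delta<1/q$. By Theorem 2.5 the map $h(s)\mapsto h(s+\delta)$ is uniformly bi-Lipschitz. Hence two intervals of length $1/q$ at distance at most $1/q$ have images under $h$ of comparable length. Since $|j\alpha-jp/q|<1/q$ for $0\le j\le q$, we obtain
$$\ell_{m+1}\sim\ell_m,\qquad |g^j(I_m)|\sim\ell_{m+jp},\qquad g^j(I_m)\subset I_{m+jp-1}\cup I_{m+jp}\cup I_{m+jp+1}.$$
As $p$ and $q$ are coprime, $\sum_{j=0}^{q-1}\ell_{m+jp}=1$. So $g^j$ has bounded distortion on $I_m$, and $(g^j)'(x)\sim\ell_{m+jp}/\ell_m$ for $x\in I_m$.

We claim that for a small constant $c$ and all $x\in I_m$, $|z-x|\le c\ell_m$ and $j\le q$, the point $g^j(z)$ is defined and
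$$\big|\log\big((g^j)'(z)/(g^j)'(x)\big)\big|\le1/4 .$$
If this holds for all $i<j$, then $|g^i(z)-g^i(x)|\preceq c\,\ell_{m+ip}$ for those $i$. Since $\log g'$ is Lipschitz on a strip, summing over $i$ bounds the left side by a constant times $c$. This proves the claim by induction.

Put $z_m=x_m-ic'\ell_m$. If the constant $c'$ is small enough, each point of $\sigma_m$ has the form $x-iy$ with $x\in I_m$, $y\le c\ell_m$ and $y\sim\ell_m$. By the claim,
$$g^j(x-iy)=g^j(x)-iy\,(g^j)'(x)(1+e),\qquad |e|\le1/2 .$$
This point lies at distance $\sim\ell_{m+jp}$ below $\mathbf R$, and at distance $\preceq\ell_{m+jp}$ from $x_{m+jp}$. The Euclidean speed of $g^j\circ\sigma_m$ is also $\preceq\ell_{m+jp}$. This gives (b). For (a), note that $\ell_m\preceq|x_l-x_m|$ whenever $l\ne m$. $\diamond$

**Proof of Proposition 3.6:** Put $\Psi_1(z)=\psi_1(e^{2\pi iz})$ and $\Psi_2=\phi\circ\Psi_1$. On a thin strip below $\mathbf R$ these maps are bounded, $1$-periodic and injective modulo $\mathbf Z$, and $\Psi_\nu\circ g=f_\nu\circ\Psi_\nu$. Fix polynomials $b_1,b_2$ and let $u_\nu=b_\nu\circ\Psi_\nu$. Let $\gamma$ be the concatenation of $\sigma_0,\dots,\sigma_{q-1}$. By Cauchy's theorem
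$$J=\int_\gamma u_2\,du_1$$
does not depend on $q$. We will show that $J=0$. We omit the index $\nu$ in statements which hold for both values.

*Step 1: orbits along $\gamma$ are close to a polygon.* Let $d_m=\sup_{B_m}|\operatorname{Im}z|\,|u'(z)|$. By the mean value inequality, $d_m^2\preceq\iint|u'|^2$, the integral being over the hyperbolic disk of centre $z_m$ and radius $R+1$. By Lemma 3.7(a) these disks have bounded overlap and lie in a strip whose width tends to $0$. The function $|u'|^2$ is integrable over a period, because $\Psi$ is bounded and injective modulo $\mathbf Z$. Therefore
$$\epsilon:=\sum_{\nu=1,2}\ \sum_{m=0}^{q-1}d_m(u_\nu)^2\longrightarrow0\qquad(q\to\infty).$$

For $0\le s\le1$ define vectors of $\mathbf C^q$ by
$$X(m+s)=\big(u(g^j(\sigma_m(s)))\big)_{0\le j<q},\qquad v_m=\big(u(z_{m+jp})\big)_{0\le j<q},$$
and put $L(m+s)=(1-s)v_m+sv_{m+1}$. Then $X$ and $L$ are closed curves parametrized by $[0,q]$. By Lemma 3.7(b), in the Euclidean norm,
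$$\|X'\|\preceq\sqrt\epsilon,\qquad\|L'\|\preceq\sqrt\epsilon,\qquad\|X-L\|\preceq\sqrt\epsilon.\tag{4}$$

We have $v_m=S^mv$, where $v=v_0$ and $S$ shifts the coordinates cyclically by the inverse of $p$ modulo $q$. The matrix $S$ is real and orthogonal. So $A=(S-S^{-1})/2i$ is Hermitian and anticommutes with complex conjugation. Write $a\cdot b=\sum a_jb_j$ for the bilinear product. For the polygons $L,\tilde L$ with vertices $S^ma,S^m\tilde a$,
$$\oint L\cdot d\tilde L=\frac q2\,(a+Sa)\cdot(S\tilde a-\tilde a)=iq\;a\cdot A\tilde a .$$
Suppose the closed curves $X,\tilde X$ are related to these polygons as in (4). Integration by parts gives
$$\oint X\cdot d\tilde X-\oint L\cdot d\tilde L=\oint(X-L)\cdot d\tilde X-\oint(\tilde X-\tilde L)\cdot dL=O(q\epsilon).$$
Hence
$$\frac1q\oint X\cdot d\tilde X=i\,a\cdot A\tilde a+O(\epsilon).\tag{5}$$

Let $\Pi^\pm$ be the orthogonal projections on the positive and negative spectral subspaces of $A$. Put $v^\pm=\Pi^\pm v$ and $|v|_A=\|\,|A|^{1/2}v\|$. The projections and complex conjugation commute with $S$ and do not increase norms. So (5) also applies to the images of our curves under these operations.

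*Step 2: the negative part is small.* The curve $\Psi(\gamma)$ is a positively oriented Jordan curve around $K$. Let $\Omega$ be its interior. Fix a bounded Jordan neighbourhood $W$ of $K$ on which $f$ is univalent. For large $q$ all the curves $\Psi(g^j(\gamma))$, $0\le j\le q$, lie in $W$. By induction on $j$ and the argument principle, $f^j$ is defined and univalent near $\overline\Omega$ and maps it into $W$. Thus $X$ is the boundary curve of the holomorphic map
$$F=(b\circ f^j)_{0\le j<q}:\overline\Omega\to\mathbf C^q .$$

For a holomorphic map $Y$, Green's formula reads $\frac1{2i}\oint\overline Y\cdot dY=\iint_\Omega\|Y'\|^2$. We apply it to $\Pi^-F$ and to $F$, and use (5):
$$-|v^-|_A^2+O(\epsilon)=\frac2q\iint_\Omega\|\Pi^-F'\|^2\ \ge\ 0,$$
$$|v^+|_A^2-|v^-|_A^2+O(\epsilon)=\frac2q\iint_\Omega\|F'\|^2\ \le\ 2\iint_W|b'|^2 .$$
The last inequality uses the univalence of each $f^j$. It follows that
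$$|v^-|_A\preceq\sqrt\epsilon,\qquad|v^+|_A\preceq1.\tag{6}$$

*Step 3: the moments vanish.* Let $X,v$ correspond to $u_2$, and $\tilde X,\tilde v$ to $u_1$. Each $g^j(\gamma)$ is homotopic to $\gamma$ modulo $\mathbf Z$, so $\oint X\cdot d\tilde X=qJ$. Complex conjugation exchanges the two spectral subspaces and preserves $|\cdot|_A$. Therefore (5), (6) and the Cauchy–Schwarz inequality give
$$|J|\le|v^+|_A\,|\tilde v^-|_A+|v^-|_A\,|\tilde v^+|_A+O(\epsilon)\preceq\sqrt\epsilon .$$
Letting $q\to\infty$ we get $J=0$.

With $b_2(z)=z$ and $b_1(z)=z^n$, this says that $\oint\phi(z)z^{n-1}dz=0$ around $K_1$ for all $n\ge1$. By Cauchy's formula, $\phi$ is the sum of a function holomorphic near $K_1$ and a function holomorphic on $\mathbf C-K_1$ which vanishes at infinity. All Laurent coefficients of the second function vanish. So $\phi$ extends holomorphically over $K_1$.

The map $\phi$ takes Jordan curves closely surrounding $K_1$ injectively to Jordan curves closely surrounding $K_2$. By the argument principle the extension is univalent and $\phi(K_1)=K_2$. The conjugacy relation extends by analytic continuation.

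Finally take $b(z)=z$. The mean of the coordinates is constant along $L$. By (4) and the maximum principle, $\frac1q\sum_{j<q}f^j$ is within $O(\sqrt\epsilon)$ of a constant on $K$. This map fixes every fixed point of $f$ in $K$, so there is at most one. $\diamond$

**Proof of Theorem 3.1:** Apply Proposition 3.4 to $g$, with an extension which is holomorphic near $\mathbf T$. Then $f$ is univalent near $K_0$, and $\psi=\psi_0$ has the required property.

To compute $f'(0)$, choose $t\to\infty$ along a sequence for which $e^t\psi_t$ converges to some $\psi_\infty(z)=z+O(1)$. We have $e^tf(e^{-t}z)\to f'(0)z$. The relation $\psi_t\circ G_t=f\circ\psi_t$ then gives $\psi_\infty(e^{2\pi i\alpha}z)=f'(0)\psi_\infty(z)$, where $\alpha$ is the rotation number of $g$. So $f'(0)=e^{2\pi i\alpha}$, and $(f,K_0)$ is a Siegel pair.

By Theorem 2.3 and Proposition 3.6, an analytic conjugacy between the circle maps of two Siegel pairs is induced by a univalent conjugacy near the compacta. This conjugacy fixes $0$, since $0$ is the only fixed point in either compact. It is unique by analytic continuation.

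Suppose $\tilde\psi$ is another solution for $g$, with extension $\tilde f$ and compact $\tilde K$. By the argument principle $\tilde f$ is univalent near $\tilde K$ and preserves it. By Proposition 3.6 with $k=\mathrm{id}$, the map $\tilde\psi\circ\psi^{-1}$ extends to an entire function fixing $0$. It is $z+O(1)$ at infinity, so it is the identity. $\diamond$

We end with three consequences for germs.

**Theorem 3.8.** *Two irrationally indifferent germs are holomorphically conjugate if and only if they have Siegel compacta whose circle maps are analytically conjugate. If $K$ is a hedgehog of a nonlinearizable germ $f$, the group of germs along $K$ of univalent maps fixing $0$ and preserving $K$ is isomorphic to the analytic centralizer of the circle map.*

**Proof:** A conjugacy of germs is an isomorphism of Siegel pairs for every small Siegel compact. The first assertion thus follows from Theorems 2.3 and 3.1. If $\phi$ fixes $0$ and preserves $K$, its commutator with $f$ is the identity by Theorem 2.4. So the group in question is the automorphism group of $(f,K)$, and Theorem 3.1 applies. $\diamond$

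**Theorem 3.9.** *The boundary of a Siegel compact carries no invariant line field.*

**Proof:** Let $\mu$ be an $f$-invariant Beltrami coefficient vanishing off $\partial K$, with $\|\mu\|_\infty<1$. Let $\Phi(z)=z+O(1)$ be a quasiconformal homeomorphism of $\mathbf C$ with coefficient $\mu$. Then $\Phi\circ f\circ\Phi^{-1}$ is univalent near $\Phi(K)$ and has the same circle map as $(f,K)$. By Proposition 3.6 the restriction of $\Phi$ to $\mathbf C-K$ extends to an entire function, which must be a translation. By continuity $\Phi$ agrees with this translation on $\partial K$. Their derivatives then agree almost everywhere on $\partial K$, so $\mu=0$ almost everywhere. $\diamond$

The last result gives a precise sense in which hedgehogs are degenerate linearization domains. Write $\psi_g,K_g,f_g$ for the objects of Theorem 3.1.

**Theorem 3.10.** *Let $g_n$ and $g$ be analytic circle diffeomorphisms with irrational rotation numbers, with $g_n\to g$ uniformly on a complex neighbourhood of $\mathbf T$. Then $\psi_{g_n}\to\psi_g$ locally uniformly on $\mathbf E$, and $f_{g_n}\to f_g$ uniformly near $K_g$. If $g_n$ is analytically linearizable, then $K_{g_n}$ is the closure of a linearization domain of $f_{g_n}$.*

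**Proof:** The maps $\psi_{g_n}$ lie in a compact family. Let $\psi$ be a limit, and fix a small $\delta>0$. By the maximum principle the $f_{g_n}$ are uniformly bounded inside the curves $\psi_{g_n}(\{|z|=1+\delta\})$. Any limit of these maps is a holomorphic extension of $\psi\circ g\circ\psi^{-1}$ fixing $0$. By uniqueness $\psi=\psi_g$, and the limit is $f_g$.

If $g_n$ is analytically linearizable, then $f_{g_n}$ preserves a Jordan curve around $K_{g_n}$. Inside this curve it is conjugate to an irrational rotation of $\mathbf D$. An invariant continuum of such a rotation which strictly contains $0$ is a closed disk centred at $0$. $\diamond$

## References

[AIM] K. ASTALA, T. IWANIEC & G. MARTIN, *Elliptic partial differential equations and quasiconformal mappings in the plane*, Princeton University Press, 2009.

[BE] C. BONATTI & H. EYNARD-BONTEMPS, *Connectedness of the space of smooth actions of $\mathbf Z^n$ on the interval*, Ergodic Theory Dynam. Systems **36**, 2016.

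[Bi1] K. BISWAS, *Complete conjugacy invariants of nonlinearizable holomorphic dynamics*, arXiv preprint, 2009.

[Bi2] K. BISWAS, *Positive area and inaccessible fixed points for hedgehogs*, Ergodic Theory Dynam. Systems **36**, 2016.

[Do] A. DOUADY, *Disques de Siegel et anneaux de Herman*, Astérisque **152–153**, 1987, p. 151–172.

[EN1] H. EYNARD-BONTEMPS & A. NAVAS, *(Arc-)connectedness for the space of $\mathbf Z^d$-actions by $C^2$ diffeomorphisms on 1-dimensional manifolds*, arXiv preprint, 2021.

[EN2] H. EYNARD-BONTEMPS & A. NAVAS, *The space of $C^{1+ac}$ actions of $\mathbf Z^d$ on a one-dimensional manifold is path-connected*, arXiv preprint, 2023.

[Ey] H. EYNARD-BONTEMPS, *On the connectedness of the space of codimension one foliations on a closed 3-manifold*, Invent. Math. **204**, 2016.

[FK] B. FAYAD & K. KHANIN, *Smooth linearization of commuting circle diffeomorphisms*, Ann. of Math. **170**, 2009.

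[He] M. HERMAN, *Sur la conjugaison différentiable des difféomorphismes du cercle à des rotations*, Publ. Math. IHÉS **49**, 1979.

[Na] A. NAVAS, *Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$*, Compos. Math. **150**, 2014.

[PM1] R. PÉREZ-MARCO, *Fixed points and circle maps*, Acta Math. **179**, 1997, p. 243–294.

[PM2] R. PÉREZ-MARCO, *On quasi-invariant curves*, Astérisque **416**, 2020.

[PM3] R. PÉREZ-MARCO, *Unique ergodicity of hedgehogs*, arXiv:2609.28797, 2026.

[Po] Ch. POMMERENKE, *Univalent functions*, Vandenhoeck & Ruprecht, 1975.

[Yo1] J.-C. YOCCOZ, *Petits diviseurs en dimension 1*, Astérisque **231**, 1995.

[Yo2] J.-C. YOCCOZ, *Analytic linearization of circle diffeomorphisms*, Lecture Notes in Math. **1784**, Springer, 2002.
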